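# Winding without bubbles: everywhere discontinuous weakly harmonic maps into a torus with no harmonic spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit real-analytic metrics on the two-torus, arbitrarily close to a flat metric, that carry no harmonic sphere of any dimension but admit everywhere discontinuous weakly harmonic maps in every domain dimension $n\ge3$. This disproves the conjecture that the absence of harmonic spheres forces weakly harmonic maps to be smooth. The maps can have arbitrarily small energy and be constant outside a ball, and every smooth map of a closed ball into the torus is an $L^2$-limit of everywhere discontinuous weakly harmonic maps. The singularities are produced by winding along closed geodesics.

## 1. Introduction

Let $N\subset\mathbb R^L$ be a closed Riemannian manifold with second fundamental form $A$, and let $\Omega\subset\mathbb R^n$ be open. A map $u\in H^1(\Omega;N)$ is *weakly harmonic* if $\Delta u+A(u)(\nabla u,\nabla u)=0$ in distributions. A *harmonic sphere* is a nonconstant smooth harmonic map $S^l\to N$ with $l\ge2$.

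### Previous results

Weakly harmonic maps are smooth when $n=2$ (Hélein [H]). In higher dimensions, smoothness is known under convexity assumptions on the target (Hildebrandt–Kaul–Widman [HKW]) and for tori of revolution (Rivière [R1]).

Suppose that $N$ carries no harmonic $S^l$ for $2\le l\le n-1$. Then energy-minimizing maps are smooth (Schoen–Uhlenbeck [SU]), and so are stationary harmonic maps (Lin [L, Theorem A]).

In the other direction, Rivière [R2] constructed everywhere discontinuous weakly harmonic maps $B^3\to S^2$. Recently Ziener [Z] constructed nonconstant weakly harmonic maps with constant trace. Jiang, Li and Yu [JLY] constructed stationary maps into $S^2\times\mathbb T^3$ whose singular sets have dimension $n-2$. The singularities in [R2] and [JLY] are built from harmonic two-spheres.

The following conjecture, associated with the work of Lin and of Lin–Wang [L, LW], says that harmonic spheres are the only obstruction even without stationarity.

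**Conjecture.** *If $N$ carries no harmonic $S^l$ for $2\le l\le n-1$, then every finite-energy weakly harmonic map from an $n$-dimensional domain into $N$ is smooth.*

I know of no earlier example of a singular weakly harmonic map into such a target.

### The new result

Let $\Pi:\mathbb R^2\to\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$ be the projection. We identify a metric $g$ on $\mathbb T^2$ with a periodic metric on $\mathbb R^2$. We write $|v|_p$ for the $g$-norm at $p$ and $|v|$ for the Euclidean norm. If $\Gamma$ denotes the Christoffel symbols, the tension of a smooth map $u$ into $\mathbb R^2$ is
$$\tau(u)=\Delta u+\Gamma(u)(\nabla u,\nabla u).$$
For $0\le\kappa<1/12$, define
$$g_\kappa=\Big(1-3\kappa\sin^2p_1\,(\cos p_1-\cos p_2)^2\Big)\,dp_1^2+3\,dp_2^2 .$$

**Theorem 1.** *There is $\kappa_0>0$ such that the following hold for $0<\kappa<\kappa_0$.*

**(A)** *$(\mathbb T^2,g_\kappa)$ carries no harmonic sphere of any dimension.*

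**(B)** *Let $g$ be $g_\kappa$, or any smooth metric sufficiently $C^1$-close to it. There is a constant $C_0$ with the following property. Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be bounded and open, let $u_0\in C^\infty(\mathbb R^n;\mathbb R^2)$, and let $\eta>0$. Then there is $u\in u_0+H^1_0(\Omega;\mathbb R^2)$ such that:*

1. *$\Pi\circ u:\Omega\to(\mathbb T^2,g)$ is weakly harmonic;*
2. *$\|u-u_0\|_{L^2}\le\eta$ and $\int_\Omega|\nabla(u-u_0)|^2\le C_0\int_\Omega|\tau(u_0)|_{u_0}+\eta$;*
3. *for all nonempty open sets $U\subset\Omega$ and $V\subset\mathbb R^2$, the set $U\cap u^{-1}(V)$ has positive measure.*

*If $u_0$ is constant, the extension of $\Pi\circ u$ by that constant is weakly harmonic on all of $\mathbb R^n$.*

By (3), every representative of $\Pi\circ u$ is discontinuous at every point of $\Omega$. Hence **the conjecture is false for every $n\ge3$**, even for real-analytic surfaces. Products with flat tori give counterexamples in every target dimension at least two.

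No metric on $\mathbb T^2$ carries a harmonic $S^2$: such a map is weakly conformal, hence holomorphic or antiholomorphic, hence constant. So for $n=3$ the conjecture fails on an open set of metrics whose closure contains a flat metric. The last assertion of the theorem shows that unique continuation also fails for weakly harmonic maps into these targets.

### The idea

One ingredient has a precedent in the winding mechanism of Topping [T] and Engelstein–Mendelson [EM]. There, the metric varies along an infinitely long geodesic. A transverse component of the map then acts as a source in the equation for the position along that geodesic, and drives the map out of every compact subset of the universal cover.

In [T, EM] the transverse component is a harmonic sphere, which is forbidden here. Ours is a small solution of the linearized equation normal to a closed geodesic. The resulting source lets us exchange an error in the harmonic map equation for a slightly smaller error further along the geodesic. Repeating the exchange removes the error, while the map winds without bound.

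The iteration is in the spirit of convex integration (Nash [N], Müller–Šverák [MS]). The scaling in Lemma 3 is that of Cioranescu–Murat [CM].

## 2. The cost of cancelling an error

In Sections 2–4, $g$ is any smooth periodic metric on $\mathbb R^2$. Let $G(x)=1/(4\pi|x|)$ on $\mathbb R^3$. Fix $0\le\rho\in C_c^\infty(B_1)$ with $\int\rho=1$, and put $\rho_R=R^{-3}\rho(\cdot/R)$.

A **block with data $(p,v)$** is a map $\varphi\in C^\infty(\mathbb R^3;\mathbb R^2)$ such that
$$|\partial^\beta(\varphi-p-Gv)(x)|\le C|x|^{-2-|\beta|}\qquad(|x|\ge1,\ |\beta|\le2).$$
In particular, $|\nabla\varphi|^2$ and $|\Delta\varphi|$ are $O((1+|x|)^{-4})$. Taylor expansion gives two ways to make blocks.

- If $F\in C_c^\infty(\mathbb R^3;\mathbb R^2)$, then $p+G*F$ is a block with data $(p,\int F)$.
- If $\Phi$ is a smooth $\mathbb R^2$-valued map defined near the closure of the image of $\varphi$, then $\Phi\circ\varphi$ is a block with data $(\Phi(p),d\Phi_pv)$.

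For $0\le\delta\le1$, set
$$I_\delta(\varphi)=\int_{\mathbb R^3}\big(|\tau(\varphi)|_\varphi+\delta|\nabla\varphi|^2\big),\qquad c_\delta(p,v)=\inf I_\delta(\varphi),$$
where the infimum is over blocks with data $(p,v)$. These functions are periodic in $p$. We write $c=c_0$.

**Lemma 2.**

(a) *$c_\delta(p,\lambda v)=\lambda c_\delta(p,v)$ for $\lambda\ge0$.*

(b) *$c_\delta(p,v)$ is jointly upper semicontinuous in $(g,\delta,p,v)$, with the $C^1$ topology on metrics.*

(c) *$c_\delta(p,v+v')\le c_\delta(p,v)+|v'|_p$. In particular, $0\le c_\delta(p,v)\le|v|_p$.*

*Proof.* Let $\varphi$ be a block with data $(p,v)$.

(a) For $\lambda>0$, the block $\varphi(\cdot/\lambda)$ has data $(p,\lambda v)$ and cost $\lambda I_\delta(\varphi)$. For $\lambda=0$, use the constant block.

(b) The block $\varphi+(p'-p)+(G*\rho)(v'-v)$ has data $(p',v')$. By dominated convergence, its cost is continuous in $(g,\delta,p',v')$. Take $\varphi$ nearly optimal.

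(c) The block $\varphi_R=\varphi+(G*\rho_R)v'$ has data $(p,v+v')$. As $R\to\infty$, we have $G*\rho_R\to0$ uniformly and $\nabla G*\rho_R\to0$ in $L^2$. Hence $\tau(\varphi_R)-\tau(\varphi)+\rho_Rv'\to0$ in $L^1$. Since $\varphi\to p$ at infinity, $\int\rho_R|v'|_{\varphi_R}\to|v'|_p$. Thus $\limsup I_\delta(\varphi_R)\le I_\delta(\varphi)+|v'|_p$. ∎

The next lemma explains the definition of $c_\delta$.

**Lemma 3 (insertion).** *Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be bounded and open, and let $u\in C^\infty(\mathbb R^n;\mathbb R^2)$. For every $\eta>0$ there is $w\in C_c^\infty(\Omega;\mathbb R^2)$ with $\|w\|_{L^2}<\eta$ and*
$$\int_\Omega\big(|\tau(u+w)|_{u+w}+\delta|\nabla w|^2\big)\le\int_\Omega c_\delta(u,-\tau(u))+\eta .$$

*Proof.* **Step 1: a periodic array of blocks.** Let $Q=[-\frac12,\frac12]^3$, and let $\zeta\in C_c^\infty(\operatorname{int}Q)$ equal $1$ near $0$. The function $2\nabla\zeta\cdot\nabla G+G\Delta\zeta$ is the sum of $\Delta(\zeta G)$ and a unit Dirac mass, so it has integral $1$. Hence there is a smooth $\mathbb Z^3$-periodic function $B$ with
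$$\Delta B=1-2\nabla\zeta\cdot\nabla G-G\Delta\zeta\quad\text{on }Q.$$

Let $\varphi$ be a block with data $(p,v)$. For small $h>0$, put $\varphi_h(x)=\varphi(x/h^3)-p$. Define a smooth $h\mathbb Z^3$-periodic map by
$$w_h(x)=\zeta(x/h)\varphi_h(x)+h^2B(x/h)v\qquad(x\in hQ).$$
On the part of $hQ$ where $\zeta(x/h)$ is not locally equal to $1$, $|x|$ is comparable to $h$. There
$$\varphi_h=h^2G(x/h)v+O(h^4),\qquad \nabla\varphi_h=h(\nabla G)(x/h)\,v+O(h^3),\qquad\Delta\varphi_h=O(h^2).$$
By the choice of $B$, it follows that, uniformly on $hQ$,
$$w_h=\varphi_h+O(h^2),\qquad\nabla w_h=\nabla\varphi_h+O(h),\qquad\Delta w_h=\Delta\varphi_h+v+O(h^2).$$
Consequently
$$\tau(p+w_h)-v=\tau(p+\varphi_h)+O\big(h^2+h|\nabla\varphi_h|+h^2|\nabla\varphi_h|^2\big).$$

Let $\langle\cdot\rangle$ denote the average over $hQ$. By scaling, $\langle|\nabla\varphi_h|^2\rangle=\int_{h^{-2}Q}|\nabla\varphi|^2$. The corresponding identities hold for $|\Delta\varphi_h|$ and for the norm of the tension. Moreover, $|\varphi_h|\le Ch^3/|x|$ and $|\nabla\varphi_h|\le Ch^3/|x|^2$. With $M_h=1+|\nabla w_h|^2+|\Delta w_h|$, we obtain, as $h\to0$,
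$$\|w_h\|_\infty+\langle M_h\rangle\le C,\qquad\langle|w_h|+|\nabla w_h|\rangle\to0,\tag{1}$$
$$\big\langle|\tau(p+w_h)-v|_{p+w_h}+\delta|\nabla w_h|^2\big\rangle\to I_\delta(\varphi).\tag{2}$$

Regard $w_h$ as a function on $\mathbb R^n$ that depends only on the first three variables. If $F_h\ge0$ are such periodic functions and $E\subset\mathbb R^n$ is a ball or an annulus, covering by cubes of side $h$ gives
$$\limsup_{h\to0}\int_EF_h\le|E|\limsup_{h\to0}\langle F_h\rangle.\tag{3}$$

**Step 2: localization.** The function $e=c_\delta(u,-\tau(u))$ is bounded and measurable on $\Omega$. Let $x_0\in\Omega$ be a Lebesgue point of $e$, and let $\eta'>0$. Put $p=u(x_0)$ and $v=-\tau(u)(x_0)$. Choose a block with these data and with $I_\delta(\varphi)<e(x_0)+\eta'$.

For small $r$, let $D=B_r(x_0)\Subset\Omega$ and $D'=B_{(1-r)r}(x_0)$. Choose $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on $D'$. For $w=\chi w_h$,
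$$\tau(u+w)=\tau(u)+\chi\Delta w_h+\chi^2\Gamma(u+w)(\nabla w_h,\nabla w_h)+O_r(|w_h|+|\nabla w_h|),$$
$$|\nabla w|^2\le|\nabla w_h|^2+O_r(|w_h|+|\nabla w_h|).$$
For fixed $r$, the $O_r$ terms tend to zero in $L^1(D)$ by (1) and (3).

On $D$ we have $u=p+O(r)$ and $\tau(u)=-v+O(r)$. So, up to the $O_r$ terms, $|\tau(u+w)|_{u+w}$ is at most
$$|\tau(p+w_h)-v|_{p+w_h}+CrM_h\quad\text{on }D',\qquad CM_h\quad\text{on }D\setminus D',$$
with $C$ independent of $r$ and $h$. Since $|D\setminus D'|\le nr|D|$, (1)–(3) give
$$\limsup_{h\to0}\int_D\big(|\tau(u+w)|_{u+w}+\delta|\nabla w|^2\big)\le|D|\,(I_\delta(\varphi)+Cr).$$
Thus, for every sufficiently small $r$, there is $w\in C_c^\infty(D;\mathbb R^2)$ with
$$\int_D\big(|\tau(u+w)|_{u+w}+\delta|\nabla w|^2\big)\le\int_De+2\eta'|D|,\qquad\int_D|w|^2\le\eta'|D|.$$

By Vitali's covering theorem, finitely many disjoint balls of this kind cover $\Omega$ up to a set of measure less than $\eta'$. Add the corresponding maps $w$. The uncovered set contributes at most $\eta'\sup_\Omega|\tau(u)|_u$. Taking $\eta'$ small finishes the proof. ∎

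**Corollary 4.**

(a) *Every block $\varphi$ with data $(p,v)$ satisfies*
$$c(p,v)\le\int_{\mathbb R^3}c(\varphi,-\tau(\varphi)).\tag{4}$$

(b) *For every geodesic $\gamma$, the function $s\mapsto c(\gamma(s),\gamma'(s))$ is nondecreasing. It is therefore constant if $\gamma$ projects to a closed geodesic.*

*Proof.* (a) Apply Lemma 3 to $u=\varphi$ on $B_R\subset\mathbb R^3$, with $\delta=0$. The map $\varphi+w$ is a block with the same data. Let $\eta\to0$ and $R\to\infty$.

(b) Fix $T>0$. Let $\sigma$ be the uniform probability measure on the sphere $\{G=T\}$, so that $G*\sigma=\min(G,T)$. Put $\sigma_m=\sigma*\rho_{1/m}$ and $Y_m=G*\sigma_m$. The block $\gamma\circ Y_m$ has data $(\gamma(0),\gamma'(0))$ and tension $-\sigma_m\gamma'(Y_m)$. By (4),
$$c(\gamma(0),\gamma'(0))\le\int\sigma_m\,c(\gamma(Y_m),\gamma'(Y_m)).$$
On $\operatorname{supp}\sigma_m$ we have $Y_m\to T$ uniformly. By upper semicontinuity, the upper limit of the right side is at most $c(\gamma(T),\gamma'(T))$. ∎

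## 3. A criterion for everywhere discontinuous solutions

**Proposition 5.** *Suppose that*
$$c(p,v)<|v|_p\qquad\text{for all }p\text{ and all }v\ne0.\tag{5}$$
*Then the conclusions of Theorem 1(B) hold for $g$ and for all smooth metrics sufficiently $C^1$-close to $g$.*

*Proof.* By Lemma 2(a),(b) and compactness of $\mathbb T^2\times S^1$, there are $\theta\in(0,1)$ and $\delta>0$ such that
$$c_\delta(p,v)\le\theta|v|_p\quad\text{for all }p,v,\tag{6}$$
both for $g$ and for all nearby metrics. Fix one of these metrics and put
$$\mathcal T(u)=\int_\Omega|\tau(u)|_u,\qquad C_0=\delta^{-1}(1-\sqrt\theta)^{-2},\qquad\Lambda=\mathcal T(u_0)+\eta/C_0.$$
Enumerate as $(U_i,V_i)_{i\ge0}$ all pairs of open balls $U_i\subset\Omega$ and $V_i=B_{r_i}(q_i)\subset\mathbb R^2$ with rational centres and radii.

We construct smooth maps $u_i$ and balls $A_i\subset U_i$ such that $u_{i+1}-u_i\in C_c^\infty(\Omega;\mathbb R^2)$, $u_{i+1}=q_i$ on $A_i$, and
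$$\mathcal T(u_{i+1})+\delta\int_\Omega|\nabla(u_{i+1}-u_i)|^2<\theta^{i+1}\Lambda,\tag{7}$$
$$\|u_{i+1}-u_i\|_{L^2}<2^{-i-1}\min\big(\{\eta\}\cup\{r_l|A_l|^{1/2}:l<i\}\big).\tag{8}$$

Suppose $u_i$ has been constructed, so that $\mathcal T(u_i)<\theta^i\Lambda$. Lemma 3 and (6) give a map $\tilde u=u_i+w$ satisfying (7) and (8) in place of $u_{i+1}$. Let $x_i$ be the centre of $U_i$, let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and set
$$u_{i+1}=\tilde u+\chi\Big(\frac{x-x_i}r\Big)(q_i-\tilde u),\qquad A_i=B_{r/2}(x_i).$$
Both $\|u_{i+1}-\tilde u\|_{H^1}^2$ and $|\mathcal T(u_{i+1})-\mathcal T(\tilde u)|$ are $O(r^{n-2})$. Since $n\ge3$, the strict inequalities (7) and (8) persist for small $r$. This completes the construction.

By (7) and (8), $u_i$ converges strongly in $H^1(\Omega)$ to a map $u\in u_0+H_0^1$ satisfying assertion (2) of the theorem. By (8),
$$\|u-q_l\|_{L^2(A_l)}\le\|u-u_{l+1}\|_{L^2}<r_l|A_l|^{1/2}.$$
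So $u\in V_l$ on a subset of $A_l$ of positive measure. This proves assertion (3).

Let $\iota:\mathbb R^2\to\mathbb R^L$ be $\Pi$ followed by an isometric embedding of the torus. The maps $\hat u_i=\iota\circ u_i$ are uniformly bounded, converge strongly in $H^1$ to $\iota\circ u$, and satisfy
$$\Delta\hat u_i+A(\hat u_i)(\nabla\hat u_i,\nabla\hat u_i)=d\iota(\tau(u_i)).$$
The right side tends to zero in $L^1$ by (7). The quadratic term converges in $L^1$ by strong convergence. This proves assertion (1). If $u_0$ is constant, then every $u_i$ equals that constant outside a compact subset of $\Omega$, and the same limit can be taken on $\mathbb R^n$. ∎

## 4. Errors along a closed geodesic can be removed

This section contains our winding mechanism.

**Proposition 6.** *Let $\gamma$ be a unit-speed geodesic that projects to a closed geodesic. Let $K(s)$ be the Gauss curvature at $\gamma(s)$, and assume that the normal derivative of the Gauss curvature vanishes along $\gamma$. Suppose there are $a>0$, $t\in\mathbb R$ and $j\in C^2([0,\pi/2])$ such that*
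$$j''=\Big(\frac2{\sin^2\alpha}-a^2K(t+a\alpha)\Big)j,\qquad j(0)=j(\pi/2)=0,\tag{9}$$
$$\int_0^{\pi/2}K'(t+a\alpha)\,j(\alpha)^2\,d\alpha>0.\tag{10}$$
*Then $c(\gamma(s),\gamma'(s))=0$ for all $s$.*

*Proof.* By Corollary 4(b), $c(\gamma,\gamma')$ is a constant $c_\gamma\in[0,1]$.

**Step 1: the potential of a disc.** Let $D=\{x\in\mathbb R^3:x_3=0,\ |x|\le1\}$. On $\mathbb R^3\setminus D$ use oblate spheroidal coordinates
$$x_1+ix_2=\sqrt{(1+\xi^2)(1-\mu^2)}\,e^{i\vartheta},\qquad x_3=\xi\mu,\qquad\xi>0,\quad|\mu|\le1.$$
The function $\xi$ extends continuously by $0$ to $D$. We have $dx=(\xi^2+\mu^2)\,d\xi\,d\mu\,d\vartheta$ and, on functions independent of $\vartheta$,
$$\Delta=\frac{\partial_\xi(1+\xi^2)\partial_\xi+\partial_\mu(1-\mu^2)\partial_\mu}{\xi^2+\mu^2}.$$
Put $\alpha=\operatorname{arccot}\xi\in(0,\pi/2]$. Off $D$, direct calculation gives
$$\Delta\alpha=0,\qquad\nabla\alpha\cdot\nabla\mu=0,\qquad|\nabla\alpha|^2=\frac1{(1+\xi^2)(\xi^2+\mu^2)},$$
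$$|\nabla\alpha|^2dx=d\alpha\,d\mu\,d\vartheta,\qquad\Delta\big(j(\alpha)\mu\big)=|\nabla\alpha|^2\Big(j''-\frac{2j}{\sin^2\alpha}\Big)\mu.\tag{11}$$
These formulas show that $|\nabla\alpha|^2\in L^1\cap L^{7/4}(\mathbb R^3)$.

The function $\alpha$ is continuous, harmonic off $D$, and equal to its maximum on $D$. It is therefore superharmonic. Also $\alpha\sim1/|x|$ at infinity. Hence $\alpha=G*\sigma$ for a positive measure $\sigma$ on $D$ of mass $4\pi$.

**Step 2: a normal mode that vanishes on the disc.** Define
$$Y=t+a\alpha,\qquad\psi=j(\alpha)\mu,\qquad F=K(Y)|\nabla Y|^2\psi.$$
By the boundary conditions in (9), $\psi$ extends continuously by $0$ to $D$ and tends to $0$ at infinity. Both $\psi$ and $F$ are odd in $x_3$, and $F\in L^1\cap L^{7/4}$.

Choose $F_m\in C_c^\infty(\mathbb R^3)$, odd in $x_3$, with $F_m\to F$ in $L^1\cap L^{7/4}$. Put $\psi_m=G*F_m$. Since $G\in L^{7/3}+L^\infty$, we have $\psi_m\to G*F$ uniformly. In particular, $G*F$ is continuous and vanishes at infinity. The gradients converge in $L^2$, because
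$$\int|\nabla(\psi_m-\psi_l)|^2=\int(F_m-F_l)(\psi_m-\psi_l).$$

We claim that $G*F=\psi$. By (9) and (11), $-\Delta\psi=F$ off $D$. Near a point of $D$ that is not on its edge, $\psi$ is $C^2$ up to $D$ from each side. The two one-sided values of $\partial_3\psi$ agree by oddness, so the equation holds across $D$ there. Thus $\psi-G*F$ is continuous on $\mathbb R^3$ and harmonic off a circle. A circle has zero capacity, so $\psi-G*F$ is harmonic everywhere. It vanishes at infinity, which proves the claim.

Now define the integrable function
$$H=-\tfrac12K'(Y)\psi^2|\nabla Y|^2-2K(Y)\psi\,\nabla Y\cdot\nabla\psi.\tag{12}$$
By (11), an integration by parts in $\alpha$, and (10),
$$\mathcal A:=\int_{\mathbb R^3}H=\frac{4\pi}3\int_0^{\pi/2}\Big(-\frac{a^2}2K'j^2-2aKjj'\Big)d\alpha=\frac{2\pi a^2}3\int_0^{\pi/2}K'j^2\,d\alpha>0.$$
Here $K$ and $K'$ are evaluated at $t+a\alpha$.

Put $\sigma_m=\sigma*\rho_{1/m}$ and $Y_m=t+aG*\sigma_m$. Then $Y_m\to Y$ uniformly and $\nabla Y_m\to\nabla Y$ in $L^2$. Let $H_m$ be given by (12) with $(Y_m,\psi_m)$ in place of $(Y,\psi)$. We have
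$$H_m\to H,\qquad K(Y_m)|\nabla Y_m|^2\psi_m-F_m\to0\qquad\text{in }L^1.\tag{13}$$

**Step 3: the block.** Let $\nu$ be a unit normal field along $\gamma$, and put $\Phi(s,y)=\exp_{\gamma(s)}(y\nu(s))$. On a strip $|y|<y_0$, this is a local diffeomorphism, and
$$\Phi^*g=E(s,y)\,ds^2+dy^2$$
with $E$ periodic in $s$. The Jacobi equation for $\sqrt E$ and the assumption on the normal derivative of the curvature give
$$E=1-K(s)y^2+y^4E_4(s,y)$$
with $E_4$ smooth. In these coordinates, the tension of a map $(S,N)$ has components
$$\tau^s=\Delta S+\frac{E_s}{2E}|\nabla S|^2+\frac{E_y}E\nabla S\cdot\nabla N,\qquad\tau^y=\Delta N-\frac{E_y}2|\nabla S|^2.\tag{14}$$

Fix $\eta>0$. Choose $\tilde H\in C_c^\infty(\mathbb R^3)$ with $\int\tilde H=\mathcal A$ and $\|H-\tilde H\|_{L^1}<\eta$. Put $Z=G*\tilde H$. For small $\varepsilon>0$, define
$$\varphi_m=\Phi\big(Y_m+\varepsilon^2Z,\ \varepsilon\psi_m\big).$$
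Since $\int F_m=0$, this is a block with data
$$\big(\gamma(t),\ (4\pi a+\varepsilon^2\mathcal A)\gamma'(t)\big).$$

Let $W_m=|\nabla Y_m|^2+|\nabla\psi_m|^2+|\nabla Z|^2$, which is bounded in $L^1$. Expanding (14) gives
$$\tau^s=-a\sigma_m+\varepsilon^2(H_m-\tilde H)+O(\varepsilon^4W_m),$$
$$\tau^y=\varepsilon\big(K(Y_m)|\nabla Y_m|^2\psi_m-F_m\big)+O(\varepsilon^3W_m).$$
The implied constants may depend on $Z$, but not on $m$ or $\varepsilon$. By (13), for small $\varepsilon$,
$$-\tau(\varphi_m)=a\sigma_m\,\partial_s\Phi+R_m,\qquad\limsup_{m\to\infty}\int|R_m|_{\varphi_m}\le2\eta\varepsilon^2+C_\eta\varepsilon^3.$$
Here $\partial_s\Phi$ is evaluated at $(Y_m+\varepsilon^2Z,\varepsilon\psi_m)$.

**Step 4: conclusion.** By (4) and Lemma 2(a),(c),
$$(4\pi a+\varepsilon^2\mathcal A)\,c_\gamma\le a\int\sigma_m\,c(\varphi_m,\partial_s\Phi)+\int|R_m|_{\varphi_m}.\tag{15}$$
The support of $\sigma_m$ lies within distance $1/m$ of $D$, where $\psi=0$. Hence $\sup_{\operatorname{supp}\sigma_m}|\psi_m|\to0$. Upper semicontinuity and periodicity give
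$$\limsup_{y\to0}\ \sup_s\ c\big(\Phi(s,y),\partial_s\Phi(s,y)\big)\le c_\gamma.$$
Letting $m\to\infty$ in (15), we obtain
$$(4\pi a+\varepsilon^2\mathcal A)\,c_\gamma\le4\pi a\,c_\gamma+2\eta\varepsilon^2+C_\eta\varepsilon^3.$$
Therefore $\mathcal A\,c_\gamma\le2\eta+C_\eta\varepsilon$. Let $\varepsilon\to0$ and then $\eta\to0$. Since $\mathcal A>0$, we get $c_\gamma=0$. ∎

## 5. Existence of the normal mode

**Lemma 7.** *Let $k$ be a smooth nonconstant periodic function with mean $\bar k>0$. For every sufficiently small $\kappa>0$, there are $a,t,j$ satisfying (9) and (10) with $K=\kappa k$.*

*Proof.* **Step 1: the regular solution.** Put $W=2/\sin^2\alpha$ and $U=W-2/\alpha^2$. The function $U$ extends smoothly to $[0,\pi/2]$. For $q\in L^\infty(0,\pi/2)$, consider
$$h(\alpha)=1+\int_0^\alpha\beta^{-4}\int_0^\beta r^4\big(U(r)-q(r)\big)h(r)\,dr\,d\beta.$$
This is a Volterra equation with bounded kernel, so it has a unique solution $h_q$. The functions $h_q,h_q',h_q''$ are bounded in terms of $\|q\|_\infty$. The function $j_q=\alpha^2h_q$ solves $j''=(W-q)j$, and it is $C^2$ when $q$ is continuous. The Arzelà–Ascoli theorem and uniqueness give
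$$q_i\overset{*}{\rightharpoonup}q\ \text{ in }L^\infty\quad\Longrightarrow\quad h_{q_i}\to h_q\ \text{ in }C^1.\tag{16}$$
For the constants $q=4$ and $q=16$,
$$j_4=\sin^2\alpha,\qquad j_{16}=\sin^2\alpha-\tfrac65\sin^4\alpha.$$
Their values at $\pi/2$ are $1$ and $-1/5$.

**Step 2: the boundary condition.** Let $k_1,k_2$ be the periodic functions of mean zero with $k_1'=k-\bar k$ and $k_2'=k_1$. Since $k$ is nonconstant, we can fix $b$ with $k_2(b)>0$. For $a>0$, put
$$t=b-a\pi/2,\qquad\omega(\alpha)=t+a\alpha,\qquad\lambda=\kappa a^2,\qquad q=\lambda k(\omega).$$
For every continuous periodic function $P$, the functions $P(\omega)$ converge weak-$*$ to the mean of $P$ as $a\to\infty$.

Let $a$ range over the interval on which $4\le\kappa a^2\bar k\le16$. Both endpoints tend to infinity as $\kappa\to0$. By (16), for small $\kappa$ the value $j_q(\pi/2)$ is positive at the left endpoint and negative at the right endpoint. It is continuous in $a$, so it vanishes at some $a=a(\kappa)$. The function $j=j_q$ then satisfies (9).

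**Step 3: the sign.** Suppose (10) fails along a sequence $\kappa\to0$. Pass to a subsequence with $\lambda\to\lambda_*$. By (16), $j\to j_*:=j_{\lambda_*\bar k}$ in $C^1$. Since $j_*\not\equiv0$ and $j_*(\pi/2)=0$, we have $j_*'(\pi/2)\ne0$.

Put $z=j^2=\alpha^4h_q^2$. Then $z=z'=0$ at both endpoints, $z''(0)=0$, and $z''(\pi/2)=2j'(\pi/2)^2$. Three integrations by parts on $(0,\pi/2)$ give
$$a^3\int k'(\omega)z=2k_2(b)\,j'(\pi/2)^2-\int k_2(\omega)z'''.\tag{17}$$
The equation for $j$ implies
$$z'''=4(W-q)z'+2(W-q)'z.$$
The mean of $k_2k'$ equals the mean of $-k_1k_1'$, which is zero. So $k_2k'$ has a periodic primitive $k_3$. Integrating the term containing $q'$ by parts gives
$$\int k_2(\omega)z'''=\int k_2(\omega)\,(4Wz'+2W'z)+\lambda\int(2k_3-4kk_2)(\omega)\,z'.$$

By (16) and $z=\alpha^4h_q^2$, the functions $z'$, $Wz'$ and $W'z$ converge uniformly. The first term on the right therefore tends to zero, since $k_2$ has mean zero. The second tends to a constant multiple of $\int(j_*^2)'=0$.

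Thus the right side of (17) tends to $2k_2(b)j_*'(\pi/2)^2>0$. This contradicts the failure of (10). ∎

## 6. Proof of Theorem 1

Write $g_\kappa=f\,dp_1^2+3\,dp_2^2$, where
$$f=1-3\kappa\,d^2\sin^2p_1,\qquad d=\cos p_1-\cos p_2.$$

**Proof of (A).** A smooth harmonic map $S^l\to\mathbb T^2$ with $l\ge2$ lifts to a map $(X_1,X_2):S^l\to\mathbb R^2$ satisfying
$$\Delta X_1+\Big\langle\frac{\partial_1f}{2f}\nabla X_1+\frac{\partial_2f}f\nabla X_2,\ \nabla X_1\Big\rangle=0,\qquad\Delta X_2=\frac{\partial_2f}6|\nabla X_1|^2.$$
By the strong maximum principle, $X_1$ is constant. Then $X_2$ is harmonic, so it is constant too.

**Proof of (B).** By Proposition 5, it suffices to verify (5) for $g_\kappa$.

*Step 1: two closed geodesics.* The set $\{d=0\}$ is the union of the lines $p_2=\pm p_1\pmod{2\pi}$. Along these lines $f=1$ and $df=0$, so the Christoffel symbols vanish. Hence the four curves
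$$s\mapsto(\pm s/2,\pm s/2)$$
are unit-speed geodesics that project to closed geodesics. They are permuted by the isometries $p_1\mapsto-p_1$ and $p_2\mapsto-p_2$. It is enough to check the hypotheses of Proposition 6 for $\gamma(s)=(s/2,s/2)$.

The Gauss curvature is
$$-\frac{\partial_2^2\sqrt f}{3\sqrt f}=\kappa M+O(d^2),\qquad M=\sin^2p_1\,(\sin^2p_2+d\cos p_2).$$
Along $\gamma$ it equals $\kappa\sin^4(s/2)$. A normal vector to $\gamma$ is $3\partial_1-\partial_2$. On $p_1=p_2$ we have
$$\partial_1M=\sin^3p_1\cos p_1,\qquad\partial_2M=3\sin^3p_1\cos p_1.$$
So the normal derivative of the curvature vanishes along $\gamma$.

Apply Lemma 7 with $k(s)=\sin^4(s/2)$, and then Proposition 6. For all small $\kappa>0$, we obtain
$$c(q,e)=0\tag{18}$$
whenever $q$ lies on one of the lines $p_2=\pm p_1\pmod{2\pi}$ and $e$ is either unit tangent vector to that line.

*Step 2: every geodesic meets one of these lines obliquely.* In the flat metric $g_0=dp_1^2+3\,dp_2^2$, the two families of lines meet at $60^\circ$. Thus, for every direction, there is a family to which it is neither parallel nor orthogonal. Every $g_0$-geodesic ray therefore crosses one of the lines, at a positive time, transversally and non-orthogonally.

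Such a crossing persists under small changes of $\kappa$ and of the initial data, by the implicit function theorem. By compactness of $\mathbb T^2\times S^1$, for all small $\kappa$ every $g_\kappa$-geodesic ray has such a crossing.

*Step 3: verification of (5).* Let $|v|_p=1$. Follow the geodesic with initial data $(p,v)$ to such a crossing point $q$, and let $v'$ be its velocity there. Choose the unit tangent $e$ to the line so that $\beta=g_\kappa(v',e)>0$. Corollary 4(b), Lemma 2 and (18) give
$$c(p,v)\le c(q,v')\le\beta\,c(q,e)+|v'-\beta e|_q=\sqrt{1-\beta^2}<1.$$
By homogeneity, (5) holds. This proves Theorem 1. ∎
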